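\documentclass{amsart}
\usepackage{amssymb,stmaryrd}
\newcommand{\jump}[1]{\llbracket#1\rrbracket}
\newcommand{\RR}{\mathbb R}
\newcommand{\XX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sR}{\mathsf R}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\bff}{\mathbf f}
\newcommand{\ini}{^{\rm in}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[From the Euler equations to a Boussinesq transmission problem]{Long Water Waves Meeting a Partially Immersed Obstacle: from the Euler Equations to a Boussinesq Transmission Problem}
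\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\begin{center}{\bf Abstract}\end{center}
We consider the nonlinear free surface Euler equations, without surface tension, around a fixed partially immersed obstacle with vertical walls. In the Boussinesq regime $\varepsilon\sim\mu\ll1$, we prove that their solutions exist on the time scale $1/\varepsilon$, and we determine their behavior up to an error $O(\mu)$. They are described by a boundary layer and by the Boussinesq transmission problem of Bresch, Lannes and M\'etivier, provided that the inertia coefficient of this problem is corrected by an explicit term of order $\sqrt\mu$. Without the correction the model still converges, but its error is of exact order $\sqrt\mu$ unless the incoming waves are symmetric. For localized data the solution exists up to any multiple of $1/\varepsilon$, and the outgoing waves solve two Korteweg--de Vries equations with explicit data.

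\medskip
\noindent{\bf Keywords:} Wave-structure interaction, Water waves, Boussinesq system, Transmission problem, Long time existence, Boundary layer.
\end{small}

\section{Introduction}

\subsection{General setting}

Reduced models for the interaction of waves with floating structures have been much studied since the work of Lannes \cite{L17}; see for instance \cite{IL,BLM,BL,BCM}. One chooses a shallow water system away from the object, constrains the surface under the object, and connects the two regions through the conservation of mass and energy. Consider a fixed obstacle with vertical walls at $X=\pm R$, which leaves a gap of height $h_{\rm w}(X)\in(0,1)$ above a flat bottom. Bresch, Lannes and M\'etivier \cite{BLM} obtained in this way the system
\begin{equation}\label{B1}
\begin{cases}\partial_\tau\eta+\partial_Xq=0,\\
(1-\frac\mu3\partial_X^2)\partial_\tau q+\varepsilon\partial_X(q^2)+(1+\varepsilon\eta)\partial_X\eta=0,\end{cases}\qquad |X|>R,
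\end{equation}
for the elevation $\eta$ and the discharge $q$, with the transmission conditions
\begin{equation}\label{B2}
q(\tau,\pm R)=Q(\tau),\qquad
\alpha\frac{dQ}{d\tau}+\Big[\eta+\frac\varepsilon2\eta^2-\frac\mu3\partial_\tau\partial_Xq\Big]_{X=-R}^{X=R}=0 .
\end{equation}
Here $\varepsilon$ measures the amplitude and $\mu$ the shallowness, and $\alpha$ takes the value
$$\alpha_0=\int_{-R}^R\frac{dX}{h_{\rm w}(X)}.$$
They proved that this problem is well posed on the time scale $1/\varepsilon$ when $\varepsilon\sim\mu$.

This leaves open whether \eqref{B1}--\eqref{B2} describes actual water waves. Without an obstacle, the Boussinesq and Korteweg--de Vries (KdV) approximations are known to hold for times of order $1/\varepsilon$ \cite{Craig,SW,BCL,ASL}, and the error of the Boussinesq systems is then $O(\mu)$. With an obstacle much less is known. The linearized Euler equations were solved by Lannes and Ming \cite{LM}, and their scattering theory is studied in \cite{MOT}. Nonlinear results with contact points concern walls that reach the bottom \cite{ABZ}, a priori estimates near a beach \cite{Po}, or capillary waves \cite{MW}, and they do not address the long wave limit. Paulsen \cite{Pa} recently justified the shallow water limit of the \emph{linear} equations over a step in the bottom. He points out there that the derivation of the transmission models, and of their boundary layers, from the water waves equations is an open problem.

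We solve this problem for \eqref{B1}--\eqref{B2}, starting from the nonlinear equations. Our results are the following.
\begin{enumerate}
\item The Euler equations with the obstacle have a unique smooth solution on the time scale $1/\varepsilon$. On this whole interval it agrees, up to $O(\mu)$, with the sum of a boundary layer and of the solution of \eqref{B1}--\eqref{B2} in which $\alpha$ is taken equal to
\begin{equation}\label{astar}
\begin{gathered}
\alpha_*=\alpha_0+\sqrt\mu\,\big(K(h_{\rm w}(R))+K(h_{\rm w}(-R))\big),\\
K(h)=\frac1\pi\Big(\frac{1+h^2}h\ln\frac{1+h}{1-h}+2\ln\frac{1-h^2}{4h}\Big)>0 .
\end{gathered}
\end{equation}
\item With $\alpha=\alpha_0$ the error is $O(\sqrt\mu)$, and in general it is no smaller. The original model thus omits an effect which is larger than the nonlinear and dispersive terms that it retains.
\item For localized data the Euler solution exists up to the time $T/\varepsilon$ for \emph{every} $T$, and the waves leaving the obstacle solve two KdV equations.
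\end{enumerate}
To our knowledge, this is the first derivation of a dispersive wave-structure model from the nonlinear Euler equations.

The main difficulty is located at the walls. There the horizontal velocity at the surface drops to zero across a layer of width $\sqrt\mu$. The linearized equations have therefore a growth rate of order $(\varepsilon/\sqrt\mu)|Q(\tau)|$, rather than $\varepsilon$, and a uniform bound on $Q$ would only give an amplification factor $\exp(C/\sqrt\mu)$. However, the waves radiate away from the obstacle, so that $Q$ is square integrable in time. When $\varepsilon\sim\mu$ this is exactly what is needed:
\begin{equation}\label{key}
\frac{\varepsilon}{\sqrt\mu}\int_0^{T/\varepsilon}|Q|\,d\tau\le\Big(\frac{\varepsilon T}\mu\Big)^{1/2}\|Q\|_{L^2}.
\end{equation}

Several of our tools are borrowed. The reflection across a vertical wall is used as in \cite{ABZ}. The shape derivative formula and the good unknown for the linearized equations come from \cite{L05}. The Newton scheme with smoothing is that of \cite{Moser}; see \cite{ASL,TZ} for its use with a small parameter. The number $K(h)$ is the classical excess resistance of a step \cite{Sm}, and such blockage coefficients are familiar in formal time harmonic theories \cite{Tuck}. Moving objects, sloping walls and two horizontal dimensions are not treated here.

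\subsection{Organization of the paper}

Section \ref{S2} presents the Euler equations and derives the coefficient $\alpha_*$. The results are stated in Section \ref{S3}. Section \ref{S4} contains the estimates on the long wave models, and Section \ref{S5} those on the Dirichlet--Neumann operator. An approximate solution of the Euler equations is constructed in Section \ref{S6}, and the linearized equations are studied in Section \ref{S7}. The proofs are completed in Section \ref{S8}.

\subsection{Notations}

- We take $\varepsilon=\mu=\delta^2$. Any other fixed ratio $\varepsilon/\mu$ reduces to this one by multiplying $\eta$ and $q$ by a constant.\\
- The variables $(t,x,z)$ are scaled with the depth. The walls are at $x=\pm L$, with $L=R/\delta$, and $y=|x|-L$ is the distance to the obstacle. The slow variables are $\tau=\delta t$ and $Y=\delta y$. A dot stands for $d/d\tau$.\\
- A function on the exterior domain is a pair $f=(f^+,f^-)$ of functions of $y>0$, or of $Y>0$. Norms are summed over both sides, and $\jump f=f^+-f^-$, evaluated at $Y=0$ if $f$ depends on $Y$. Horizontal velocities are counted positively \emph{away} from the obstacle.\\
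- Constants are independent of $\delta$, which is always assumed small. They may depend on the obstacle, on the data and on $T$.\\
- We fix $d>0$ with $5d\le1-h_{\rm w}(\pm R)$, and we set $\Sigma_j=\RR_y\times(-jd,0)$.\\
- We use smooth cutoffs. The function $\beta(y)$ equals $0$ for $|y|\le1$ and $1$ for $|y|\ge2$. The function $\kappa(z)$ equals $1$ near $0$ and $0$ for $z\le-d$. The function $\vartheta(z)$ equals $1$ for $z\ge-2d$ and $0$ for $z\le-3d$. Finally $\varpi=\beta+(1-\beta)\vartheta$.

\section{Derivation of the model}\label{S2}

\subsection{Basic equations}

Depth and gravity are equal to one, and $h_{\rm w}\in C^\infty([-R,R];(0,1))$. The obstacle is the set $\{|x|\le L,\ z\ge-1+h_{\rm w}(\delta x)\}$. At rest, the fluid domain $\Omega_0$ consists of the two half strips $S^\pm=\{\pm x>L,\ -1<z<0\}$ and of the channel under the obstacle. We write $S=S^+\cup S^-$.

Let $z=\zeta$ be the free surface and $\psi$ the trace of the velocity potential on it. The potential $\Phi$ is harmonic, has a finite Dirichlet integral, and satisfies $\partial_n\Phi=0$ on the bottom and on the obstacle. Denote by $(V,B)$ the value of $(\Phi_y,\Phi_z)$ at the surface, and set $G[\zeta]\psi=B-\zeta_yV$. The irrotational Euler equations for $U=(\zeta,\psi)$ read
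\begin{equation}\label{E}
F(U):=\partial_tU+\cN(U)=0,\qquad
\cN(U)=\begin{pmatrix}-G[\zeta]\psi\\ \zeta+\frac12\psi_y^2-\frac12(1+\zeta_y^2)B^2\end{pmatrix}.
\end{equation}
As usual, $\psi$ is defined up to a function of time, the same on both sides.

A regular surface with a positive Taylor coefficient meets a vertical wall at a right angle \cite{ABZ}. Accordingly, we extend $\zeta^\pm$ and $\psi^\pm$ to even functions of $y\in\RR$, so that $V$ is odd. All Sobolev norms in $y$ refer to these extensions. We set
$$|\psi|_s=\|\psi_y\|_{H^{s-1/2}}+\delta^{1/2}\Big|\int_0^1(\psi^+-\psi^-)\,dy\Big|,\qquad |U|_s=\|\zeta\|_{H^s}+|\psi|_s .$$
The second term in $|\psi|_s$ accounts for the energy in the channel; compare \cite{LM}. We denote by $\XX^s$ the corresponding Banach space, and $\XX^\infty=\bigcap_s\XX^s$. The quantities to be compared with the models are
$$\eta_{\rm E}(\tau,Y)=\frac1\mu\zeta(t,y),\qquad q_{\rm E}(\tau,Y)=\frac1\mu\int_{-1}^{\zeta(t,y)}\Phi_y\,dz .$$

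\subsection{The inertia of the flow under the obstacle}

For $0<\gamma\le1$, a subscript $\gamma$ on a Sobolev space indicates the weight $e^{\gamma|y|}$. We use the following fact, which is obtained by expanding in the basis $\cos(j\pi z)$. Suppose that $\nabla v\in L^2(S^\pm)$, that $v_z=0$ at the bottom, and that $\Delta v$ and $v_z|_{z=0}$ are in $L^2_\gamma$. Then $v$ has a limit $v_\infty$ as $y\to\infty$, and these three norms control $v-v_\infty$ in $H^1_{\gamma/2}(S^\pm)$. Suppose in addition that the sources are smooth and even, and that $v_y=0$ on the wall. Then reflection and local elliptic regularity give the corresponding bounds in $H^k_{\gamma/2}(\Sigma_3)$.

\begin{proposition}\label{chi}
There is a harmonic function $\chi$ on $\Omega_0$, with $\partial_n\chi=0$ on all of $\partial\Omega_0$, such that
$$\chi=\pm\Big(y+\frac{\alpha_\delta}{2\delta}\Big)+\Lambda^\pm(y,z)\quad\mbox{on }S^\pm,$$
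where $\Lambda^\pm$ is bounded in $H^1_{1/2}(S^\pm)$. Moreover $\alpha_\delta=\alpha_*+O(\delta^2)$.
\end{proposition}

\begin{proof}
{\bf a)} Let $H(x)$ be the height of $\Omega_0$ above the point $x$, and let $\chi_0=\int_0^x1/H$. Differentiating the vertical average of a test function $v$, we find
$$-\int_{\Omega_0}\nabla\chi_0\cdot\nabla v=\ell_+(v)+\ell_-(v)+\ell_0(v),\qquad \ell_0(v)=\int_{\Omega_0\cap\{|x|<L\}}\frac{H'}{H^2}(1+z)v_z .$$
Here $\ell_\pm(v)$ is the jump of this average at $x=\pm L$, from left to right. For the norm $\|\nabla v\|_{L^2}$, the forms $\ell_\pm$ are bounded and $\ell_0$ is $O(\delta^{1/2})$. Let $e$ represent their sum in the Dirichlet scalar product, and let $e_\infty^\pm$ be its limits. Up to a constant, $\chi=\chi_0+e$ has the required form.

Both $\chi$ and $\chi_0$ have flux one through every vertical section. Hence $\int\nabla\chi_0\cdot\nabla e=0$ and $\int\nabla\chi\cdot\nabla e=e_\infty^+-e_\infty^-$. It follows that
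$$\alpha_\delta=\alpha_0+\delta(e_\infty^+-e_\infty^-)=\alpha_0+\delta\|\nabla e\|_{L^2}^2 .$$

{\bf b)} Consider next a single step, with $H=1$ for $x>0$ and $H=h$ for $x<0$. It is the conformal image of the strip $0<{\rm Im}\,w<1$ under
$$x+i(1+z)=\frac1\pi\Big(\ln\frac{1+u}{1-u}-h\ln\frac{u+h}{u-h}\Big),\qquad u^2=\frac{e^{\pi w}+h^2}{e^{\pi w}+1},$$
and $\chi={\rm Re}\,w$. Letting $w\to\pm\infty$ along the real axis gives
$$\pi e_\infty^+=\ln\frac{1-h^2}4+h\ln\frac{1+h}{1-h},\qquad \pi e_\infty^-=\ln\frac{4h^2}{1-h^2}-\frac1h\ln\frac{1+h}{1-h}.$$
Thus $\|\nabla e\|^2_{L^2}=K(h)$ in this case. This number is positive because $e_x=-1$ on the wall.

{\bf c)} Place the solution of b) with $h=h_{\rm w}(\pm R)$ at $x=\pm L$. Subtract its limit in the narrow part, and cut it off just before $x=0$. Then carry it to $\Omega_0$ by the vertical dilation of ratio $h_{\rm w}(\delta x)/h_{\rm w}(\pm R)$ in the channel. The differential of this map is ${\rm Id}+O(\delta(1+|x\mp L|))$, and the gradient of the step solution decays exponentially. The resulting functions $e_\pm$ have disjoint supports and satisfy
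\begin{gather*}
\int\nabla e_\pm\cdot\nabla v=\ell_\pm(v)+O(\delta)\|\nabla v\|_{L^2},\\
\|\nabla e_\pm\|_{L^2}^2=K(h_{\rm w}(\pm R))+O(\delta),\qquad\ell_0(e_\pm)=O(\delta).
\end{gather*}
Therefore $e'=e-e_+-e_-$ satisfies $\int\nabla e'\cdot\nabla v=\ell_0(v)+O(\delta)\|\nabla v\|_{L^2}$. Taking $v=e'$ and $v=e_\pm$, we see that $\|\nabla e'\|_{L^2}^2$ and $\int\nabla e'\cdot\nabla e_\pm$ are $O(\delta)$. The expansion of $\alpha_\delta$ follows.
\end{proof}

We write $\hat\chi=\Lambda^\pm\pm(1-\beta)y$. This function is even and smooth on $\Sigma_3$, and it decays exponentially with all its derivatives.

\begin{lemma}\label{Neu}
Let $b_0\in L^2_\gamma(S)$, extended by zero in the channel, and $b_1\in L^2_\gamma(\RR_+)^2$. Set $M^\pm=\int_{S^\pm}b_0+\int_0^\infty b_1^\pm$. There is a function $N$, linear in $b=(b_0,b_1)$, such that $\Delta N=-b_0$ in $\Omega_0$, $N_z=b_1$ at the surface, $\partial_nN=0$ elsewhere, and
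$$N=n^\pm-\beta M^\pm y+\hat N\quad\mbox{on }S^\pm,\qquad |n^\pm|+\|\hat N\|_{H^1_{\gamma/2}(S)}\le C\|b\|_{L^2_\gamma},$$
with constants $n^+=-n^-$. The flux of $N$ through the channel is zero.
\end{lemma}

\begin{proof}
The sources for $N_1=N+\beta M^\pm y$ have zero total mass on each side. By the Poincar\'e inequality, they define a form $\ell$ with $|\ell(v)|\le C\|b\|_{L^2_\gamma}\|\nabla v\|_{L^2(S)}$. Let $N_1$ represent $\ell$. Its limits $n^\pm$ satisfy $n^+-n^-=\int\nabla N_1\cdot\nabla\chi=\ell(\chi)$. This is $O(\|b\|_{L^2_\gamma})$, because $\ell$ does not see the large constants $\pm\alpha_\delta/2\delta$. We normalize $N_1$ by $n^++n^-=0$. The last assertion is the divergence theorem on $S^\pm$.
\end{proof}

\subsection{Reformulation as a transmission problem}

Formally, a long wave with flux $\mu Q$ under the obstacle has a potential close to $\mu Q\chi$ near the obstacle, up to a function of time. The linearized Bernoulli equation then gives $\alpha_\delta\dot Q+\jump\eta\approx0$, which explains \eqref{astar}. In the notation of this paper, \eqref{B1}--\eqref{B2} reads
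\begin{equation}\label{B}
\begin{cases}\eta_\tau+q_Y=0,\quad q_\tau+\Pi_Y=0&(Y>0),\\ q^\pm=\pm Q,\quad\alpha\dot Q+\jump\Pi=0&(Y=0),\end{cases}
\qquad\Pi=\eta+\mu\big(\tfrac12\eta^2+q^2-\tfrac13q_{Y\tau}\big).
\end{equation}

\section{Statement of the main results and sketch of the proof}\label{S3}

\subsection{Initial data}

We fix data $(\eta\ini,q\ini)$ in $H^\infty(\RR_+)$ which vanish at $Y=0$ with all their derivatives. This covers waves that are initially away from the obstacle, and no smallness is required. The incoming waves are $\ff^\pm=\frac12(\eta\ini-q\ini)^\pm$. For the Euler equations we take any family $U\ini\in\XX^\infty$ such that
\begin{equation}\label{data}
|U\ini-U^{\rm ref}|_s\le C_s\delta^{7/2}\quad\mbox{for all }s,\qquad U^{\rm ref}=\Big(\delta^2\eta\ini(\delta y),\ \delta\int_0^{\delta y}q\ini\Big).
\end{equation}
Since $U^{\rm ref}$ is of size $\delta^{3/2}$, this allows arbitrary smooth perturbations of relative size $\mu$, including short waves. Given $T>0$, the time intervals are $J=[0,T/\mu]$ for $\tau$ and $I=[0,T\delta^{-3}]$ for $t$.

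\subsection{The main theorems}

\begin{theorem}\label{T1}
There are $T,C>0$ such that, for $\mu$ small enough, the following holds. The Euler equations \eqref{E} have a unique solution $U\in C^2(I;\XX^\infty)$ with $U(0)=U\ini$. The problem \eqref{B} with $\alpha=\alpha_*$ and data $(\eta\ini,q\ini)$ has a solution $(\eta,q,Q)$ on $J$. For all $\tau\in J$,
\begin{equation}\label{main}
\Big\|\eta_{\rm E}-\eta+\sqrt\mu\,\dot Q(\tau)\,\Lambda\Big(\frac Y{\sqrt\mu},0\Big)\Big\|_{L^2(\RR_+)}+\|q_{\rm E}-q\|_{L^2(\RR_+)}\le C\mu .
\end{equation}
\end{theorem}

\begin{remark}\textup{The boundary layer in \eqref{main} has amplitude $O(\sqrt\mu)$ and norm $O(\mu^{3/4})$ in $L^2$. It has the same width as the dispersive layer of \cite{BLM}, but its profile is that of a two-dimensional potential flow.}
\end{remark}

\begin{theorem}\label{T2}
Let $(\eta_0,q_0)$ solve \eqref{B} with the same data and with $\alpha=\alpha_0$. Decreasing $T$ if necessary, one has on $J$
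$$\|\eta_{\rm E}-\eta_0\|_{L^2}+\|q_{\rm E}-q_0\|_{L^2}\le C\sqrt\mu .$$
If $\ff^+\not\equiv\ff^-$, there are $c,\tau_0,T_1>0$ such that, for $\mu$ small, each of these two norms is at least $c\sqrt\mu$ for all $\tau\in[\tau_0,T_1/\mu]$.
\end{theorem}

For the last result, define $Q$ and $\fg_0$ by
\begin{equation}\label{filter}
\begin{gathered}
\alpha_*\dot Q+2Q=-2(\ff^+-\ff^-)(\tau),\qquad Q(0)=0,\\
\fg_0^\pm(\xi)=\begin{cases}\frac12(\eta\ini+q\ini)^\pm(\xi)&(\xi\ge0),\\ \ff^\pm(-\xi)\pm Q(-\xi)&(\xi<0).\end{cases}
\end{gathered}
\end{equation}

\begin{theorem}\label{T3}
Assume in addition that the data decay rapidly with all their derivatives. Let $\fg^\pm(s,\xi)$ solve
$$\fg_s+\tfrac32\fg\fg_\xi+\tfrac16\fg_{\xi\xi\xi}=0\quad\mbox{on }\RR,\qquad\fg(0)=\fg_0 .$$
For every $T>0$ and for $\mu$ small enough, \eqref{E} has a unique solution in $C^2(I;\XX^\infty)$ with data $U\ini$. It satisfies \eqref{main} with $Q$ given by \eqref{filter} and with
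$$\eta=\fg(\mu\tau,Y-\tau)+\ff(Y+\tau),\qquad q=\fg(\mu\tau,Y-\tau)-\ff(Y+\tau).$$
\end{theorem}

\subsection{Outline of the proof}

We use two classes of families of smooth functions, indexed by $\delta$. Let $n$ be a large integer.
\begin{itemize}
\item $\rho(\tau)$ belongs to $\cT$ if its derivatives up to order $n$ are bounded in $L^2(J)$.
\item $f(\tau,Y)$ belongs to $\cO$ if its derivatives up to order $n$ are bounded in $L^\infty_\tau L^2_Y\cap L^\infty_YL^2_\tau$ on $J\times\RR_+$. We also allow a smooth dependence on $z\in[-1,0]$.
\end{itemize}
Higher derivatives are required to lie in the same spaces, without a uniform bound. The class $\cO$ is an algebra, and its traces at $Y=0$ belong to $\cT$. The proof involves a fixed number of operations, each of which costs a fixed number of derivatives. We keep the same names for the classes after such a loss, and we choose $n$ large enough at the end.

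\begin{definition}\label{prof}
A \emph{long wave profile} on $J$ is a family $\eta,q\in\cO$, $Q\in\cT$, with initial values $(\eta\ini,q\ini)$, such that
$$\eta_\tau+q_Y,\ \ q_\tau+\Pi_Y\ \in\mu^2\cO,\qquad q^\pm|_{Y=0}\mp Q,\ \ \alpha_*\dot Q+\jump\eta\ \in\mu\cT .$$
\end{definition}

\begin{theorem}\label{T4}
There is an absolute integer $n$ with the following property. Let $T>0$ be arbitrary and let $(\eta,q,Q)$ be a long wave profile on $J$. For $\mu$ small, \eqref{E} has a unique solution in $C^2(I;\XX^\infty)$ with data $U\ini$, and \eqref{main} holds.
\end{theorem}

In Section \ref{S4} we show that the Boussinesq and KdV equations provide profiles. To prove Theorem \ref{T4}, we complete the profile by boundary layers and small outgoing waves, so as to reduce the residual in \eqref{E} to $\delta^{7/2}$ in $L^1(I)$. By \eqref{key}, the linearized equations are uniformly stable in the energy norm. Higher derivatives do not commute with the obstacle and cost a factor $\delta^{-3}$, but this factor does not depend on their order. A Newton scheme then converges, because $\delta^{7/2}$ is smaller, by a power of $\delta$, than the inverse of the length of $I$.

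\section{Uniform estimates for the long wave models}\label{S4}

\subsection{The Boussinesq system}

We use the following result of \cite[Propositions 3.2, 4.5, 7.1 and Corollary 3.1]{BLM}. For our data and for any $m\ge5$, there are $T,C>0$ such that \eqref{B} has a unique solution in $C^\infty(J;H^\infty)$, with
\begin{equation}\label{BLMest}
\begin{aligned}
\sup_J\|\partial_\tau^j(\eta,q)\|_{H^1}&\le C&&(j\le m-4),\\
\|\partial_\tau^j(\eta,q)(0)\|_{H^{m+1-j}}&\le C&&(j\le m+1).
\end{aligned}
\end{equation}
The bounds are written there for $\eta+\frac\mu2\eta^2$, which is equivalent. They are uniform for $\alpha$ in a compact subset of $(0,\infty)$, since a dilation of $(\tau,Y)$ reduces the problem to $\alpha=1$.

\begin{proposition}\label{PB}
Given $n$, there is $T>0$ such that the solution of \eqref{B}, with $\alpha=\alpha_0$ or $\alpha=\alpha_*$, satisfies $\eta,q\in\cO$ and $Q\in\cT$. For $\alpha=\alpha_*$ it is a long wave profile.
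\end{proposition}

\begin{proof}
{\bf a)} We show by induction on $\ell$ that any prescribed number of time derivatives of $\partial_Y^\ell(\eta,q)$ are bounded in $L^2\cap L^\infty$, if $m$ is large. For $\ell=0$ this is \eqref{BLMest}. Assume it up to order $\ell$. The first equation gives it for $\partial_Y^{\ell+1}q$. With $h=1+\mu\eta$, the second equation shows that $Z=\partial_Y^{\ell+1}\eta$ solves
$$\tfrac\mu3Z_{\tau\tau}+hZ=f:=-\partial_Y^\ell q_\tau-\mu\partial_Y^{\ell+1}(q^2)-\mu[\partial_Y^\ell,\eta]\eta_Y ,$$
and the time derivatives of $f$ are bounded. Setting $\mathsf D=-\frac\mu{3h}\partial_\tau^2$, we have
$$Z=\sum_{i<k}\mathsf D^i(f/h)+Z_k,\qquad Z_k=\mathsf D^kZ .$$
The function $Z_k$ solves the same equation as $Z$, with the source $h\mathsf D^k(f/h)=O(\mu^k)$. By \eqref{BLMest}, its Cauchy data are $O(\mu^k)$. For each $Y$, the quantity $e=(\frac\mu3(\partial_\tau Z_k)^2+hZ_k^2)^{1/2}$ satisfies $\partial_\tau e\le C\mu e+C\mu^{-1/2}|\mathsf D^k(f/h)|$. Hence $e=O(\mu^{k-3/2})$ in $L^2\cap L^\infty$ on $J$. By the equation, $\partial_\tau^jZ_k=O(\mu^{k-(j+3)/2})$, which is bounded for $k$ large.

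{\bf b)} We now have
\begin{equation}\label{wave}
(\partial_\tau\pm\partial_Y)(\eta\pm q)=O(\mu)\quad\mbox{in }L^\infty(J;H^k),
\end{equation}
and likewise for the time derivatives. The right-hand side is thus bounded in $L^1(J;L^2)$. Integration along the characteristics bounds $\eta-q$ in $L^\infty_YL^2_\tau$. The transmission conditions give
\begin{equation}\label{Qode}
\alpha\dot Q+2Q=-\jump{\eta-q}-\jump{\Pi-\eta}.
\end{equation}
The last term is $O(\mu)$ pointwise, hence bounded in $L^2(J)$. Therefore $Q$ is bounded in $L^2(J)$, and so is the trace of $\eta+q=(\eta-q)+2q$ at $Y=0$. Integrating along the outgoing characteristics bounds $\eta+q$ in $L^\infty_YL^2_\tau$. The same argument applies to the time derivatives, and \eqref{wave} then gives the $Y$ derivatives. Finally $\jump{\Pi-\eta}\in\mu\cT$, because $\cO$ is an algebra.
\end{proof}

\begin{proposition}\label{Palpha}
Let $(\eta,q,Q)$ and $(\eta_0,q_0,Q_0)$ solve \eqref{B} with $\alpha_*$ and $\alpha_0$ respectively. Then $\|\eta-\eta_0\|_{L^2}$ and $\|q-q_0\|_{L^2}$ satisfy the upper and lower bounds of Theorem \ref{T2}.
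\end{proposition}

\begin{proof}
Let $\lambda=\alpha_*-\alpha_0$, which is a positive multiple of $\delta$. Define $p\in\cT$ by $\alpha_0\dot p+2p=\dot Q$ and $p(0)=0$. By \eqref{wave} and the flatness of the data, the derivatives of $Q$ at $\tau=0$ are $O(\mu)$. We can therefore extend $p$ to $\tau<0$ with an $H^4(\RR_-)$ norm of order $\mu$. Set
$$(\bar\eta,\bar q)^\pm=(\eta,q)^\pm\pm\lambda p(\tau-Y)\,(1,1),\qquad\bar Q=Q+\lambda p .$$
This triple satisfies $\bar\eta_\tau+\bar q_Y=0$ and $\bar q^\pm|_{Y=0}=\pm\bar Q$. It satisfies the other two equations of \eqref{B}, with $\alpha=\alpha_0$, up to errors $O(\delta^3)$ in $L^2(\RR_+)$ and in $\RR$.

Denote by a tilde its difference with $(\eta_0,q_0,Q_0)$, and let
$$e=\sum_\pm\int_0^\infty\Big(\big(1+\tfrac\mu2(\eta_0+\bar\eta)\big)\tilde\eta^2+\tilde q^2+\tfrac\mu3\tilde q_Y^2\Big)dY+\alpha_0\tilde Q^2 .$$
Multiply the second equation by $\tilde q$ and integrate by parts. The boundary terms $\mu(q_0+\bar q)^\pm\tilde Q^2$ cancel between the two sides, and we find $\dot e\le C\mu e+C\delta^3e^{1/2}$. Since $e(0)=O(\delta^6)$, we get $e^{1/2}\le C\delta^3(1+\tau)$ on $J$. This proves the upper bound.

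Suppose now that $\ff^+\not\equiv\ff^-$ on $[0,\tau_0]$. By \eqref{wave} and \eqref{Qode}, $Q$ converges in $C^1([0,\tau_0])$ to the solution of the ODE in \eqref{filter} with $\alpha_0$ in place of $\alpha_*$. This limit is not constant, so $\|p\|_{L^2(0,\tau_0)}\ge c>0$ for $\delta$ small. For $\tau\ge\tau_0$, both norms are then at least $c\lambda-C\delta^3(1+\tau)$. The lower bound follows for $T_1$ small.
\end{proof}

\subsection{The KdV approximation}

\begin{proposition}\label{PK}
For all $T$ and $n$, the functions $\eta,q$ of Theorem \ref{T3} can be modified by elements of $\mu\cO$ so as to form a long wave profile with the function $Q$ of \eqref{filter}.
\end{proposition}

\begin{proof}
Since the data are flat at $Y=0$, the function $\fg_0$ is bounded in the Schwartz class. The KdV flow is global in this class and is bounded on bounded sets for bounded times \cite{Kato}. Hence $\fg(\mu\tau,Y-\tau)\in\cO$ and $\fg(\mu\tau,-\tau)-\fg_0(-\tau)\in\mu\cT$. With \eqref{filter}, this gives the two boundary relations of Definition \ref{prof}. They are not affected by corrections in $\mu\cO$.

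Let $\fk=-\frac38\fg^2-\frac1{12}\fg_{\xi\xi}$, so that $\fg_s=2\fk_\xi$. Let $D=\partial_Y(\frac32\ff^2-\ff\fg+\frac13\ff'')$, which decays rapidly in $Y+\tau$. Extend $D$ smoothly to $Y<0$, with support in $Y\ge-1$, and solve on the line
$$\partial_\tau\eta_1+\partial_Yq_1=0,\qquad\partial_\tau q_1+\partial_Y\eta_1=-D,\qquad(\eta_1,q_1)|_{\tau=0}=(-\fk,\fk)|_{s=0}.$$
By Duhamel's formula, $\eta_1,q_1\in\cO$. Now take
$$\eta=\fg+\ff+\mu(\eta_1+\fk),\qquad q=\fg-\ff+\mu(q_1-\fk).$$
Then $\eta_\tau+q_Y=\mu^2\fk_s$. Modulo $\mu^2\cO$, we have $q_\tau+\eta_Y=\mu(4\fk_\xi-D)$ and $(\Pi-\eta)_Y=\mu(D-4\fk_\xi)$. This proves the claim.
\end{proof}

\section{The Dirichlet--Neumann operator}\label{S5}

\subsection{Elliptic estimates}

For small $\zeta$, we map $\Omega_0$ onto the fluid domain by $z\mapsto z+\sigma$, where $\sigma=\kappa(z)\zeta(y)$ on $S$ and $\sigma=0$ in the channel. The Laplace equation becomes $\nabla\cdot A\nabla u=0$, with
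$$A=\begin{pmatrix}1+\sigma_z&-\sigma_y\\-\sigma_y&(1+\sigma_y^2)/(1+\sigma_z)\end{pmatrix}.$$
Note that $A={\rm Id}$ outside $\Sigma_1$. We denote by $\cH\psi$ the transformed potential. If $u=\cH\psi$, then at $z=0$
$$B=u_z,\qquad V=u_y-\zeta_yu_z,\qquad G[\zeta]\psi=(A\nabla u)_2 .$$

\begin{lemma}\label{ell}
Let $\|\zeta\|_{W^{3,\infty}}$ be small. Let $f_0$ be an even function supported in $S$, and let $\mathbf j=(j_1,j_2)$ be supported in $\Sigma_1$, with $j_1$ odd and $j_2$ even. There is a unique $u$, with $\nabla u\in L^2$ and trace $\psi$, such that
$$\int_{\Omega_0}A\nabla u\cdot\nabla v=\int_S(\mathbf j\cdot\nabla v+f_0v)$$
for all $v\in H^1(\Omega_0)$ that vanish at the surface. For all integers $s\ge0$,
$$\|\nabla u\|_{L^2(\Omega_0)}+\|\nabla u\|_{H^s(\Sigma_3)}\le C_s\big(D_s+\|\zeta\|_{W^{s+1,\infty}}D_0\big),$$
where $D_s=|\psi|_s+\|\mathbf j\|_{H^s}+\|f_0\|_{L^2(S)}+\|f_0\|_{H^{s-1}(\Sigma_4)}$, without the last term if $s=0$. Moreover $C^{-1}|\psi|_0\le\|\nabla\cH\psi\|_{L^2(\Omega_0)}\le C|\psi|_0$.
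\end{lemma}

\begin{proof}
Let $\psi^\dagger=\frac{\cosh((1+z)D_y)}{\cosh D_y}\psi$ and $m^\pm=\int_0^1\psi^\pm$. Take $\varpi\psi^\dagger+(1-\varpi)m^\pm$ on $S^\pm$, and interpolate linearly in $x$ between $m^-$ and $m^+$ in the channel. This extension of $\psi$ has a gradient of norm at most $C|\psi|_0$. Conversely, the trace theorem controls $\|\psi_y\|_{H^{-1/2}}$ by $\|\nabla u\|_{L^2}$. Integrating $u_x$ over a rectangle that runs through the channel gives $|m^+-m^-|\le C\delta^{-1/2}\|\nabla u\|_{L^2}$. The case $s=0$ follows from the Lax--Milgram lemma and from the Poincar\'e inequality on $S$.

After even reflection, $u$ solves the equation in the strip $\Sigma_4$, which contains no obstacle. Boundary regularity for the Dirichlet problem, applied to $u-\psi^\dagger$, gives on nested strips $\Sigma'\subset\Sigma''$
$$\|\nabla u\|_{H^s(\Sigma')}\le C\Big(D_s+\sum_{k=1}^s\|A\|_{W^{k,\infty}}\big(\|\nabla u\|_{H^{s-k}(\Sigma'')}+D_{s-k}\big)\Big).$$
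We conclude by induction on $s$ and by the interpolation inequality
\begin{equation}\label{interp}
\|b\|_{W^{p+j,\infty}}\|f\|_{H^{\nu+k-j}}\le C\big(\|b\|_{W^{p,\infty}}\|f\|_{H^{\nu+k}}+\|b\|_{W^{p+k,\infty}}\|f\|_{H^\nu}\big),
\end{equation}
valid for $0\le j\le k$, together with its analogue for two $W^{k,\infty}$ norms.
\end{proof}

\subsection{Tame estimates and linearization}

The matrix $A$ is an analytic function of $\nabla\sigma$. The derivatives of $\cH\psi$ with respect to $\zeta$ therefore solve problems of the type considered in Lemma \ref{ell}. For instance, the first one has zero trace, and $\mathbf j=-(dA)\nabla\cH\psi$. By this lemma, the trace theorem and \eqref{interp}, there are an absolute integer $r$ and $c_0>0$ such that, for $|U|_r\le c_0$ and $1\le k\le3$,
\begin{equation}\label{tame}
\begin{gathered}
|\cN(U)|_s\le C_s|U|_{s+r},\\
|d^k\cN(U)(W_1,\dots,W_k)|_s\le C_s\sum_i\big(|W_i|_{s+r}+|U|_{s+r}|W_i|_r\big)\prod_{j\ne i}|W_j|_r .
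\end{gathered}
\end{equation}
The maps $U\mapsto V$ and $U\mapsto B$ satisfy the same bounds with values in $H^s$. For functions of $t\in I$ we set
$$\|W\|_s=\sup_I\sum_{j\le2}|\partial_t^jW|_s,\qquad\|\bff\|_s^*=\int_I|\bff|_s\,dt+\sup_I\big(|\bff|_s+|\partial_t\bff|_s\big).$$
If $\|U\|_r$ and $\|U+W\|_r$ are at most $c_0$, we deduce that $\|F(U)\|_s^*\le C_s\delta^{-3}\|U\|_{s+r}$. If moreover $\|U\|_{2r},\|W\|_{2r}\le1$, then
\begin{equation}\label{quad}
\|F(U+W)-F(U)-dF(U)W\|_r^*\le C\delta^{-3}\|W\|_{2r}^2 .
\end{equation}
The linear estimate $\|dF(U)W\|_r^*\le C\delta^{-3}\|W\|_{2r}$ holds for all $W$.

The formula of \cite{L05} for the shape derivative remains valid here:
$$d_\zeta G[\zeta](\theta)\psi=-G[\zeta](B\theta)-(V\theta)_y .$$
Indeed, the variation of the potential at a fixed physical point is harmonic, and its trace is $-B\theta$. It is even near the walls, and it coincides with the variation of $\cH\psi$ outside $\Sigma_1$. It thus has finite energy and satisfies the Neumann condition. It remains to differentiate $\Phi_z-\zeta_y\Phi_y$ at $z=\zeta$ and to use $\Phi_{zz}=-\Phi_{yy}$.

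For $W=(w_1,w_2)$, introduce the good unknown $W^\sharp=(\theta,\varphi)=(w_1,w_2-Bw_1)$. A direct computation shows that, for any $U$, the equation $dF(U)W=\bff$ is equivalent to
\begin{equation}\label{lin}
\begin{cases}\theta_t+(V\theta)_y-G[\zeta]\varphi=f_1,\\ \varphi_t+V\varphi_y+a\theta=f_2,\end{cases}\qquad a=1+B_t+VB_y,\quad(f_1,f_2)=\bff^\sharp .
\end{equation}
Its growth rate will be measured by
$$\cA[U](t)=\|(\zeta_t,\zeta_y,V_y,a_t,a_y)(t)\|_{W^{2,\infty}} .$$
By \eqref{tame}, after increasing $r$, we have $|\cA[U]-\cA[U']|\le C\|U-U'\|_r$ when $\|U\|_r,\|U'\|_r\le c_0$.

\section{Construction of an approximate solution}\label{S6}

\begin{proposition}\label{Papp}
Let $s$ be given, and let $(\eta,q,Q)$ be a long wave profile with $n$ large enough. There is $U^a\in C^\infty(I;\XX^\infty)$ which satisfies \eqref{main} in place of $U$, and such that
$$\|U^a\|_s\le C\delta^{3/2},\qquad\|F(U^a)\|_s^*+|U^a(0)-U^{\rm ref}|_s\le C\delta^{7/2},\qquad\int_I\cA[U^a]\,dt\le C .$$
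\end{proposition}

\subsection{Two-scale functions}

Let $\cB$ be the class of families $b(\tau,y,z)$, even or odd in $y\in\RR$, whose derivatives up to order $n$ in $(\tau,y,z)$ are bounded in $L^2(J;L^2_\gamma)$ for some fixed $\gamma>0$. For $k\le p$, let $\cK^{p,k}$ consist of the functions
$$\delta^p\beta(y)f(\tau,\delta y,z)+\delta^kb(\tau,y,z),\qquad f\in\cO,\quad b\in\cB,$$
the first term being extended to $y<0$ by parity. The $L^\infty_YL^2_\tau$ bound in the definition of $\cO$ shows that $\beta'f$ and $(\beta^2-\beta)f$ belong to $\cB$. Hence
\begin{equation}\label{rules}
\partial_t\cK^{p,k}\subset\cK^{p+1,k+1},\qquad\partial_y\cK^{p,k}\subset\cK^{p+1,k},\qquad\cK^{p,k}\cK^{p',k'}\subset\cK^{p+p',k+k'} .
\end{equation}
These classes are also stable under $\partial_z$, and under composition with smooth functions that vanish at $0$. By the Cauchy--Schwarz inequality, as in \eqref{key},
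\begin{equation}\label{L1}
\int_I\|v\|_{H^s}\,dt\le C(\delta^{p-7/2}+\delta^{k-2}),\qquad\int_I\|v\|_{W^{s,\infty}}\,dt\le C(\delta^{p-3}+\delta^{k-2})
\end{equation}
for $v\in\cK^{p,k}$. Moreover $\sup_I\|v\|_{H^s}\le C(\delta^{p-1/2}+\delta^k)$.

From now on, $\Phi$ denotes an approximate potential on the fixed domain $\Omega_0$. It will always have finite energy, be harmonic in the channel, satisfy the Neumann condition on the solid boundaries, and be even near the walls. The residuals of $(\zeta,\Phi)$ are $\sR_0=\nabla\cdot A\nabla\Phi$ on $S$ and, at $z=0$,
$$\sR_1=\zeta_t-(A\nabla\Phi)_2,\qquad\sR_2=\Phi_t+\zeta-\zeta_t\Phi_z+\tfrac12(\Phi_y-\zeta_y\Phi_z)^2+\tfrac12\Phi_z^2 .$$
The discharge $\mathsf q=\int_{-1}^0(A\nabla\Phi)_1\,dz$ satisfies
\begin{equation}\label{mass}
\zeta_t+\mathsf q_y=\sR_1+\int_{-1}^0\sR_0\,dz .
\end{equation}

For $3\le k\le6$, let $m=\max(k,4)$. We say that $(\zeta,\Phi)$ is \emph{of order $k$} if $\zeta\in\cK^{2,2}$, if $\Phi_y\in\cK^{2,2}$ and $\Phi_z\in\cK^{3,2}$ on $\Sigma_2$, and if
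$$\sR_0\in b_0+\delta^7\beta\cO,\qquad\sR_1\in b_1+\delta^7\beta\cO,\qquad\sR_2\in b_2+\rho^\pm(\tau)+\beta\sR_*+\delta^6\beta\cO,$$
with the following properties:
\begin{itemize}
\item $b_0,b_1\in\delta^k\cB$ and $b_2\in\delta^{\min(k+1,6)}\cB$;
\item the masses $M^\pm$ of $(b_0,b_1)$, defined in Lemma \ref{Neu}, belong to $\delta^m\cT$;
\item $\rho^\pm\in\delta^4\cT$ if $k=3$, and $\rho^\pm=0$ if $k\ge4$;
\item $\sR_*(\tau,Y)$ vanishes at $Y=0$, and $\partial_Y\sR_*\in\delta^6\cO$.
\end{itemize}
The condition on the masses is automatic for $k\ge4$.

\subsection{The first approximation}

Set $w=q+\delta^2(\frac16q_{YY}-\eta q)$. Define $c_1(\tau)$ by $\dot c_1=-\frac12(\eta^++\eta^-)|_{Y=0}$ and $c_1(0)=0$. Let
$$\phi_0^\pm=c_1\pm\tfrac12\alpha_\delta Q,\qquad\phi=\phi_0+\int_0^Yw,\qquad P=\phi-\frac{\delta^2}2Z^2\phi_{YY}+\frac{\delta^4}{24}Z^4\phi_{YYYY},$$
where $Z=1+z+\delta^2\kappa\eta$. By Definition \ref{prof} and Proposition \ref{chi},
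\begin{equation}\label{phi0}
\dot\phi_0+\eta|_{Y=0}\in\delta^2\cT .
\end{equation}
We define
\begin{align*}
\Phi^0&=\delta c_1+\delta^2Q\chi+\delta\beta(P-\phi_0\mp QY),\\
\zeta^0&=\delta^2\beta\eta+\delta^2(1-\beta)\eta|_{Y=0}-\delta^3\dot Q\hat\chi|_{z=0},
\end{align*}
where the last term of $\Phi^0$ is absent in the channel. On $S^\pm$ we have equivalently $\Phi^0=\delta\beta P+\delta(1-\beta)\phi_0+\delta^2Q\hat\chi$.

\begin{lemma}\label{first}
The pair $(\zeta^0,\Phi^0)$ is of order $3$. At $\tau=0$, its sources $b_0,b_1$ are $O(\delta^4)$.
\end{lemma}

\begin{proof}
{\bf a)} Consider first the outer pair $(\delta^2\eta,\delta P)$, and denote its residuals by $\sR_j^{\rm o}$. In physical coordinates, $\delta P$ is a truncated Taylor series from the bottom, with Laplacian $\frac{\delta^7}{24}Z^4\partial_Y^6\phi$. Thus $\sR_0^{\rm o}\in\delta^7\cO$. The discharge is
$$\delta^2\big((1+\delta^2\eta)w-\tfrac{\delta^2}6w_{YY}\big)+\delta^6\cO=\delta^2q+\delta^6\cO,$$
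so $\sR_1^{\rm o}\in\delta^7\cO$ by \eqref{mass}. Next,
$$\sR_2^{\rm o}\in\delta^2(\phi_\tau+\Theta)+\delta^6\cO,\qquad\Theta=\eta+\tfrac{\delta^2}2(q^2-q_{Y\tau}).$$
The equations of the profile give $w_\tau+\Theta_Y\in-\delta^2\eta(q_\tau+\eta_Y)+\delta^4\cO\subset\delta^4\cO$. We set
$$\rho=\delta^2(\dot\phi_0+\Theta|_{Y=0}),\qquad\sR_*=\delta^2\int_0^Y(w_\tau+\Theta_Y).$$
Then $\sR_2^{\rm o}\in\rho+\sR_*+\delta^6\cO$, and $\rho\in\delta^4\cT$ by \eqref{phi0}.

{\bf b)} The memberships required of $\zeta^0$ and $\nabla\Phi^0$ are clear from their formulas. By \eqref{rules}, the nonlinear terms in the residuals equal $\beta$ times those of the outer pair, modulo $\delta^4\cB$. For the linear terms, let $\pi_2=\frac12(y^2-(1+z)^2)$, which is harmonic. For bounded $y$, Taylor's formula gives
\begin{equation}\label{taylor}
P-\phi_0\mp QY=\delta^2q_Y(\tau,0)\,\pi_2+O(\delta^3),
\end{equation}
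where the remainder and its derivatives are estimated in $L^2(J)$. We use that $\chi$ is harmonic, that $\chi_z=0$ at the surface, and \eqref{phi0}. Modulo $\delta^4\cB$, we obtain
\begin{gather*}
\sR_0=\beta\sR_0^{\rm o}+\delta^3q_Y(\tau,0)\Delta(\beta\pi_2),\qquad\sR_1=\beta\sR_1^{\rm o}-\delta^3q_Y(\tau,0)(1-\beta),\\
\sR_2=\beta\sR_2^{\rm o}.
\end{gather*}
In $\sR_2$, the terms containing $\dot Q\hat\chi$ have cancelled. By the divergence theorem, $\int_{S^\pm}\Delta(\beta\pi_2)=\int_0^\infty(1-\beta)\,dy$. The terms of order $\delta^3$ therefore have zero total mass. They also vanish at $\tau=0$, since $q\ini_Y(0)=0$. Finally, $(1-\beta)\rho\in\delta^4\cB$.
\end{proof}

\subsection{Correctors}

A localized source with nonzero mass cannot be absorbed by a boundary layer alone. We let it radiate an outgoing wave.

\begin{lemma}\label{corr}
If $(\zeta,\Phi)$ is of order $k\le5$, there is a corrector $(\zeta^c,\Phi^c)$ such that $(\zeta+\zeta^c,\Phi+\Phi^c)$ is of order $k+1$. It satisfies $\zeta^c\in\cK^{m,m}$ and, on $\Sigma_2$, $\Phi^c_y\in\cK^{m,k}$ and $\Phi^c_z\in\cK^{m+1,k}$.
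\end{lemma}

\begin{proof}
{\bf a)} For each $\tau$, let $N$ be given by Lemma \ref{Neu} for the sources $(b_0,b_1)$. Then $n^\pm\in\delta^k\cT$ and $\vartheta\hat N\in\delta^k\cB$. Define $Q^c$ by
$$\alpha_\delta\dot Q^c+2Q^c=\jump{M-\rho-\delta\dot n},\qquad Q^c(0)=0 .$$
This equation is damped and $k+1\ge m$, so $Q^c\in\delta^m\cT$. Define $g^\pm(\tau)$ by
$$\delta\dot g^\pm=M^\pm\mp Q^c,\qquad g^\pm(0)=n^\pm(0).$$
Then $\dot g\in\delta^{m-1}\cT$. The equation for $Q^c$ says precisely that the function
$$c_2(\tau)=g^\pm-\frac1\delta\int_0^\tau\rho^\pm-n^\pm\mp\frac{\alpha_\delta}{2\delta}Q^c$$
is the same for both signs. We extend $\dot g$ smoothly to $\tau<0$, with compact support and with the same Sobolev bounds. Then $\dot g(\tau-Y)\in\delta^{m-1}\cO$. We set
\begin{gather*}
\Gamma=g(\tau-Y)-\tfrac{\delta^2}2(1+z)^2\ddot g(\tau-Y),\qquad\Xi=\Gamma-g(\tau)+Y\dot g(\tau),\\
\Phi^c=N+Q^c\chi+c_2+\beta\Xi,\qquad\zeta^c=-\Phi^c_t|_{z=0}-\rho-b_2,
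\end{gather*}
where $\beta\Xi$ is absent in the channel. By the choice of $g$ and $c_2$, on $S^\pm$
\begin{equation}\label{Phic}
\Phi^c=-\frac1\delta\int_0^\tau\rho+\beta\Gamma+(1-\beta)g(\tau)+\hat N+Q^c\hat\chi .
\end{equation}
The stated memberships follow from this formula.

{\bf b)} We compute the linear parts of the new residuals. We have $\Delta\Xi=-\frac{\delta^4}2(1+z)^2g^{(4)}(\tau-Y)\in\delta^{m+3}\cO$. On the support of $\beta'$, both $\Xi$ and $\Xi_y$ are of order $\delta^{m+1}$ in $L^2(J)$. Hence $\Delta\Phi^c\in-b_0+\cK^{m+3,m+1}$.

At the surface, $\Phi^c_z=b_1-\delta^2\beta\ddot g(\tau-Y)$, while \eqref{Phic} gives $\zeta^c_t\in-\delta^2\beta\ddot g(\tau-Y)+\cK^{m+3,m+1}$. Hence $\zeta^c_t-\Phi^c_z\in-b_1+\cK^{m+3,m+1}$. By definition, $\Phi^c_t+\zeta^c=-\rho-b_2$.

{\bf c)} The nonlinear parts of $\sR_0$ and $\sR_1$ come from the field
$$(A-{\rm Id})\nabla\Phi=\Big(\sigma_z\Phi_y-\sigma_y\Phi_z,\ -\sigma_y\Phi_y+\frac{\sigma_y^2-\sigma_z}{1+\sigma_z}\Phi_z\Big),$$
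which is supported in $\Sigma_1$. By \eqref{rules}, adding the corrector changes its first component by an element of $\cK^{m+2,k+2}$, and its second component by an element of $\cK^{m+3,k+2}$. The resulting changes in $\sR_0$ and $\sR_1$ are in $\cK^{m+3,k+2}$. The nonlinear part of $\sR_2$ changes by an element of $\cK^{m+2,k+2}$. Since $m\ge4$, the new pair is of order $k+1$.
\end{proof}

\subsection{Proof of Proposition \ref{Papp}}

Three applications of Lemma \ref{corr} to $(\zeta^0,\Phi^0)$ give a pair $(\zeta^a,\Phi^a)$ of order $6$. Let $\psi^a=\Phi^a|_{z=0}$ and $U^a=(\zeta^a,\psi^a)$. The quantity $\int_0^1(\psi^+-\psi^-)\,dy$ is $O(\delta)$ for $\Phi^0$ and $O(\delta^3)$ for each corrector, and so are its time derivatives. Therefore $\|U^a\|_s\le C\delta^{3/2}$.

\medskip\noindent{\bf a)} \emph{Residual.} The function $v=\cH\psi^a-\Phi^a$ has zero trace and solves the problem of Lemma \ref{ell} with $f_0=\sR_0$. This lemma, applied also to the time derivatives, bounds $\nabla v$ by $\sR_0\in\cK^{7,6}$. For the exact extension $\cH\psi^a$, the residuals are related to $F=(F_1,F_2)$ by $F_1=\sR_1$ and $F_2=\sR_2+B\sR_1$. For $\Phi^a$, we have $\sR_1\in\cK^{7,6}$ and $\partial_y\sR_2\in\cK^{7,6}$. Moreover $\sR_2\in\delta^6\cB$ for $|y|\le1$. The bound $\|F(U^a)\|_s^*\le C\delta^{7/2}$ now follows from \eqref{L1}.

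\medskip\noindent{\bf b)} \emph{Growth rate.} Up to errors $O(\delta^6)$ coming from $v$, the functions $\zeta^a$, $V$, $B$ and $a-1$ belong to $\cK^{2,2}$. Their first derivatives in $t$ and $y$ belong to $\cK^{3,2}$. The second estimate in \eqref{L1} gives $\int_I\cA[U^a]\le C$.

\medskip\noindent{\bf c)} \emph{Initial value.} The data are flat at $Y=0$, so Definition \ref{prof} shows that $Q(0)$ and $\dot Q(0)$ are $O(\delta^2)$. Together with \eqref{taylor}, this shows that the contribution of $(\zeta^0,\Phi^0)$ differs from $U^{\rm ref}$ by $O(\delta^{7/2})$ in $\XX^s$. The correctors are $O(\delta^{7/2})$ in $\XX^s$, except for the term $\hat N$ in the first one. This term is $O(\delta^4)$ at $\tau=0$, by Lemma \ref{first}.

\medskip\noindent{\bf d)} \emph{Comparison with the profile.} In the variable $y$, the estimate \eqref{main} means an error $O(\delta^{7/2})$ in $L^2$ for the elevation and for the discharge. We have $\zeta^a-\zeta^0\in\cK^{4,4}$ and
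$$\zeta^0-\delta^2\eta+\delta^3\dot Q\Lambda=-\delta^2(1-\beta)\big(\eta-\eta|_{Y=0}\pm\dot QY\big).$$
This is $O(\delta^4)$ and compactly supported, because $\eta_Y|_{Y=0}=\mp\dot Q+O(\delta^2)$.

The discharge of $\Phi^a$ at $y=0$ is $\pm\delta^2Q+O(\delta^4)$, since $\chi$ has flux one and $N$ has no flux through the channel. Also $\zeta^a_t=-\partial_y(\delta^2q)+O(\delta^4)$. By \eqref{mass}, $|\mathsf q-\delta^2q|\le C\delta^4(1+y)$. This is $O(\delta^{7/2})$ in $L^2(0,\delta^{-1/3})$. For $y\ge\delta^{-1/3}$ the boundary layers are exponentially small, and the remaining part of $\mathsf q-\delta^2q$ is in $\delta^4\cO$. The contribution of $v$ is $O(\delta^6)$. \qed

\section{Uniform estimates for the linearized equations}\label{S7}

\begin{proposition}\label{Plin}
The absolute integer $r$ can be chosen so that the following holds. Let $U\in C^2(I;\XX^\infty)$ satisfy $\|U\|_r\le c_0$ and $\int_I\cA[U]\le C_0$. For $\bff\in C^1(I;\XX^\infty)$, there is a unique $W\in C^2(I;\XX^\infty)$ with $dF(U)W=\bff$ and $W(0)=0$. With constants depending on $C_0$,
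\begin{align}
|W^\sharp(t)|_0&\le C\int_0^t|\bff|_1,\label{low}\\
\|W\|_s&\le C_s\delta^{-3}\big(\|\bff\|_{s+r}^*+\|U\|_{s+r}\|\bff\|_r^*\big)\quad\mbox{for all }s,\label{high}\\
\|W\|_0&\le C\delta^{-1/25}\|\bff\|_r^* .\label{mid}
\end{align}
\end{proposition}

\begin{proof}
We take $c_0$ small enough that $\frac12\le a\le2$, and we write $G=G[\zeta]$ and $\cA=\cA[U]$.

\medskip\noindent{\bf a)} \emph{$L^2$ bounds.} For a solution of \eqref{lin}, let $u=\cH\varphi$ and
$$E(\theta,\varphi)=\frac12\int a\theta^2\,dy+\frac12\int_{\Omega_0}A\nabla u\cdot\nabla u .$$
By Lemma \ref{ell}, $E^{1/2}$ is equivalent to $|(\theta,\varphi)|_0$. The terms $\int a\theta\,G\varphi$ cancel in its derivative, and $V$ vanishes at the walls. Hence
\begin{align*}
\frac{dE}{dt}={}&\frac12\int(a_t+Va_y-aV_y)\theta^2+\frac12\int_{\Omega_0}A_t\nabla u\cdot\nabla u-\int V\varphi_y\,G\varphi\\
&+\int a\theta f_1+\int_{\Omega_0}A\nabla u\cdot\nabla\cH f_2 .
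\end{align*}
The first two terms are at most $C\cA E$.

For the third one, set $\tilde V=\varpi V$ on $S$ and $\tilde V=0$ in the channel. This function vanishes on the walls and near the lower edges of the obstacle, and $u$ is smooth on its support. Testing the equation for $u$ with $\tilde Vu_y$ gives
$$\int V\varphi_y\,G\varphi=\int_S(A\nabla u\cdot\nabla\tilde V)u_y-\frac12\int_S(\tilde VA)_y\nabla u\cdot\nabla u .$$
Now $\nabla\varpi$ is supported in $|y|\le2$, and $|V|\le2\|V_y\|_{L^\infty}$ there because $V$ is odd. This term is thus also bounded by $C\cA E$, and
\begin{equation}\label{energy}
\frac{dE}{dt}\le C\cA E+C|(f_1,f_2)|_0E^{1/2}.
\end{equation}
Gronwall's lemma gives \eqref{low} and uniqueness.

\medskip\noindent{\bf b)} \emph{Commutators.} Let $s\ge2$ be even, so that $\partial_y^s$ preserves parities. The pair $\partial_y^s(\theta,\varphi)$ solves \eqref{lin} with the sources
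$$\partial_y^sf_1-\partial_y[\partial_y^s,V]\theta+[\partial_y^s,G]\varphi,\qquad\partial_y^sf_2-[\partial_y^s,V]\varphi_y-[\partial_y^s,a]\theta .$$
We estimate the first in $L^2$, and the commutators in the second in $H^{1/2}$, which controls $|\cdot|_0$. In the commutators with $V$ and $a$, every term carries at least one derivative on the coefficient. By \eqref{interp}, they are bounded by
\begin{equation}\label{comm}
C_s\cA\,|W^\sharp|_s+C_s(1+\|U\|_{s+r_1})|W^\sharp|_0,
\end{equation}
where $r_1$ is an absolute integer.

For the commutator with $G$, let $v=\vartheta\partial_y^su-\cH\partial_y^s\varphi$. It has zero trace and solves the problem of Lemma \ref{ell} with
$$\mathbf j=-[\partial_y^s,A]\nabla u,\qquad f_0=-[\partial_z^2,\vartheta]\partial_y^su .$$
Moreover $[\partial_y^s,G]\varphi=(A\nabla v-\mathbf j)_2$ at $z=0$. The function $u$ is harmonic within a distance $d$ of the support of $\vartheta'$, so $\|f_0\|_{L^2}\le C_s|\varphi|_0$. By \eqref{interp},
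$$\|\mathbf j\|_{H^1}\le C_s\big(\|A_y\|_{W^{1,\infty}}\|\nabla u\|_{H^s(\Sigma_1)}+\|A_y\|_{W^{s+1,\infty}}\|\nabla u\|_{L^2}\big),$$
and $\|A_y\|_{W^{1,\infty}}\le C\cA$. We apply Lemma \ref{ell} to $u$ at order $s$ and to $v$ at order $1$. It shows that $\|[\partial_y^s,G]\varphi\|_{L^2}$ is also bounded by \eqref{comm}.

The coefficient of $|W^\sharp|_0$ in \eqref{comm} is not small. However, this norm is already controlled by \eqref{low}, so that it only costs the length of $I$. Applying \eqref{energy} to $\partial_y^sW^\sharp$ and increasing $r_1$, we obtain for even $s$
\begin{equation}\label{high2}
\sup_I|W^\sharp|_s\le C_s\delta^{-3}\big(\|\bff\|^*_{s+r_1}+\|U\|_{s+r_1}\|\bff\|^*_{r_1}\big).
\end{equation}

\medskip\noindent{\bf c)} \emph{Existence.} Add $\nu\theta_{yy}$ and $\nu\varphi_{yy}$ to the right-hand sides of \eqref{lin}, with $0<\nu\le\delta^3$. After subtracting $\int_0^tf_2$ from $\varphi$, all the sources are in $H^\infty$. By Lemma \ref{ell}, $G$ maps $H^{k+1/2}$ to $H^{k-1/2}$ for $k\ge1$. The system is therefore a first order perturbation of the heat equation, and it has a smooth solution.

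The new terms in $dE/dt$ are $\nu\int a\theta\theta_{yy}\le C\nu E$ and
\begin{align*}
\nu\int\varphi_{yy}G\varphi&=\nu\int A\nabla u\cdot\nabla(\vartheta^2u_{yy})\\
&=-\nu\int(A\nabla u_y+A_y\nabla u)\cdot\nabla(\vartheta^2u_y)\le C\nu E .
\end{align*}
In the last step we used the positivity of $A$ and Young's inequality. The estimates of a) and b) thus hold uniformly in $\nu$. A weak limit as $\nu\to0$ solves \eqref{lin}, and its time regularity follows from the equations.

\medskip\noindent{\bf d)} \emph{Conclusion.} We recover $W$ from $W^\sharp$. We then recover its first two time derivatives from $W_t=\bff-d\cN(U)W$. By \eqref{tame}, increasing $r_1$ again and taking it even,
$$\|W\|_s\le C_s\big(e_{s+r_1}+\|U\|_{s+r_1}e_{r_1}\big),\qquad e_k=\sup_I|W^\sharp|_k+\|\bff\|_k^* .$$
Let $r=76r_1$. Then \eqref{high} follows from \eqref{high2}. Interpolating between \eqref{low} and \eqref{high2} with $s=75r_1$, we get $e_{r_1}\le C\delta^{-3/75}\|\bff\|_r^*$. This gives \eqref{mid}.
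\end{proof}

\section{Proof of the main theorems}\label{S8}

\subsection{Proof of Theorem \ref{T4}}

Let $s_*=1282r$, and take $U^a$ from Proposition \ref{Papp} with $s=s_*+2r$. This fixes $n$. Let $\varrho(t)$ be a smooth function with $\varrho(0)=1$ that vanishes for $t\ge1$, and set
$$U_0=U^a+\varrho\,(U\ini-U^a(0)).$$
By \eqref{data} and \eqref{tame}, both $\|U_0-U^a\|_{s_*+2r}$ and $\|F(U_0)\|_r^*$ are $O(\delta^{7/2})$. If $\|U-U_0\|_r\le\delta^3$, then $|\cA[U]-\cA[U^a]|\le C\delta^3$. Proposition \ref{Plin} therefore applies to all such $U$, with the same constant $C_0$.

\medskip\noindent{\bf a)} \emph{The iteration.} Let $\mathsf S_\lambda$ be a smooth even Fourier cutoff to the frequencies of size at most $\lambda$ in $y$, where $\lambda\ge1$. For $s\le s'$,
$$\|\mathsf S_\lambda W\|_{s'}\le C\lambda^{s'-s}\|W\|_s,\qquad\|(1-\mathsf S_\lambda)W\|_s\le C\lambda^{s-s'}\|W\|_{s'} .$$
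Set $\omega_0=\delta^{2/5}$, $\omega_{k+1}=\omega_k^{3/2}$ and $\lambda_k=\omega_k^{-1/(20r)}$. Define
$$dF(U_k)W_k=-F(U_k),\qquad W_k(0)=0,\qquad U_{k+1}=U_k+\mathsf S_{\lambda_k}W_k .$$
We claim that, for $\delta$ small and for all $k$,
\begin{equation}\label{ind}
\|U_k-U_0\|_{2r}\le\delta^3,\qquad\|F(U_k)\|_r^*\le\delta^3\omega_k,\qquad H_k:=1+\|U_k\|_{s_*+2r}\le\omega_k^{-32}.
\end{equation}
This is true for $k=0$. Assume it up to $k$. Note that $\delta^{-1/25}\le\omega_k^{-1/10}$, $\delta^{-6}\le\omega_k^{-15}$ and $\lambda_k^{2r}=\omega_k^{-1/10}$. By \eqref{mid},
\begin{equation}\label{step}
\|U_{k+1}-U_k\|_{2r}\le C\lambda_k^{2r}\|W_k\|_0\le C\delta^3\omega_k^{4/5}.
\end{equation}
Summing these bounds gives the first inequality at rank $k+1$. By \eqref{high} and \eqref{tame}, $\|W_k\|_{s_*}\le C\delta^{-6}H_k\le C\omega_k^{-47}$. Hence
\begin{equation}\label{grow}
H_{k+1}\le C\omega_k^{-15-1/10}H_k\le\omega_k^{-48}=\omega_{k+1}^{-32}.
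\end{equation}
Finally, $F(U_{k+1})$ is the sum of $dF(U_k)(\mathsf S_{\lambda_k}-1)W_k$ and of a quadratic remainder. Since $\lambda_k^{2r-s_*}=\omega_k^{64}$, \eqref{quad} gives
$$\|F(U_{k+1})\|_r^*\le C\delta^{-3}\big(\omega_k^{17}+\delta^6\omega_k^{8/5}\big)\le C\delta^3\big(\omega_k^2+\omega_k^{8/5}\big)\le\delta^3\omega_{k+1}.$$
This proves \eqref{ind}.

The first inequality in \eqref{grow} holds with any $s$ in place of $s_*$, with a constant $C_s$. It implies that $\|U_k\|_s\le C_{s,\delta}\,\omega_k^{-32}$ for all $s$. By interpolation with \eqref{step}, $U_k$ converges in every norm $\|\cdot\|_s$. The limit $U\in C^2(I;\XX^\infty)$ solves \eqref{E} with $U(0)=U\ini$.

\medskip\noindent{\bf b)} \emph{The error estimate.} Let $W=U-U_0$. By \eqref{step}, $\|W\|_{2r}\le C\delta^{3+8/25}$. By \eqref{quad},
$$\|dF(U_0)W\|_r^*\le\|F(U_0)\|_r^*+C\delta^{3+16/25}\le C\delta^{7/2}.$$
Hence $|W^\sharp|_0\le C\delta^{7/2}$ by \eqref{low}. The term $Bw_1$ is $O(\delta^{9/2})$ in $H^1$, so $|U-U^a|_0\le C\delta^{7/2}$ on $I$. By Lemma \ref{ell}, the discharges of $U$ and $U^a$ differ in $L^2$ by at most
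$$C\big(|\psi-\psi^a|_0+\|\zeta-\zeta^a\|_{W^{1,\infty}}|\psi^a|_0\big)\le C\delta^{7/2}.$$
Since $U^a$ satisfies \eqref{main}, so does $U$.

\medskip\noindent{\bf c)} \emph{Uniqueness.} Let $U+W$ be another smooth solution with the same data. As long as it remains in the ball $|\cdot|_r\le c_0$, Taylor's formula and interpolation give
$$|dF(U)W|_1\le C|W^\sharp|_{r+2}^2\le C|W^\sharp|_0|W^\sharp|_{2r+4},$$
with a constant that depends on the two solutions. By \eqref{low} and Gronwall's lemma, $W=0$ on this interval. By continuity, $W=0$ on $I$. \qed

\subsection{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

Theorem \ref{T1} follows from Theorem \ref{T4} and Proposition \ref{PB}. Theorem \ref{T2} follows from Theorem \ref{T1} and Proposition \ref{Palpha}, because the boundary layer in \eqref{main} is $O(\mu^{3/4})$ in $L^2$. Theorem \ref{T3} follows from Theorem \ref{T4} and Proposition \ref{PK}, because elements of $\mu\cO$ are $O(\mu)$ in $L^2$. \qed

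\begin{thebibliography}{99}
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, \emph{Cauchy theory for the gravity water waves system with non-localized initial data}, Ann. Inst. H. Poincar\'e C 33 (2016), 337--395.
\bibitem{ASL} B. Alvarez-Samaniego, D. Lannes, \emph{Large time existence for 3D water-waves and asymptotics}, Invent. Math. 171 (2008), 485--541.
\bibitem{BCM} G. Beck, E. Contentin, L. Martaud, \emph{Freely floating cylinder on a 3D fluid governed by the Boussinesq equations in the axisymmetric without swirl case}, arXiv:2601.03133.
\bibitem{BL} G. Beck, D. Lannes, \emph{Freely floating objects on a fluid governed by the Boussinesq equations}, Ann. Inst. H. Poincar\'e C 39 (2022), 575--646.
\bibitem{BCL} J. L. Bona, T. Colin, D. Lannes, \emph{Long wave approximations for water waves}, Arch. Ration. Mech. Anal. 178 (2005), 373--410.
\bibitem{BLM} D. Bresch, D. Lannes, G. M\'etivier, \emph{Waves interacting with a partially immersed obstacle in the Boussinesq regime}, Anal. PDE 14 (2021), 1085--1124. Statements are numbered as in arXiv:1902.04837.
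\bibitem{Craig} W. Craig, \emph{An existence theory for water waves and the Boussinesq and Korteweg--de Vries scaling limits}, Comm. Partial Differential Equations 10 (1985), 787--1003.
\bibitem{IL} T. Iguchi, D. Lannes, \emph{Hyperbolic free boundary problems and applications to wave-structure interactions}, Indiana Univ. Math. J. 70 (2021), 353--464.
\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983), 93--128.
\bibitem{L05} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005), 605--654.
\bibitem{L17} D. Lannes, \emph{On the dynamics of floating structures}, Ann. PDE 3 (2017), art. 11.
\bibitem{LM} D. Lannes, M. Ming, \emph{Well posedness of F. John's floating body problem for a fixed object}, arXiv:2407.18082.
\bibitem{MOT} D. Maity, V. Ocqueteau, M. Tucsnak, \emph{Scattering of water waves in presence of a partially immersed obstacle}, arXiv:2611.14215.
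\bibitem{MW} M. Ming, C. Wang, \emph{Local well-posedness of the capillary-gravity water waves with acute contact angles}, arXiv:2112.14001.
\bibitem{Moser} J. Moser, \emph{A new technique for the construction of solutions of nonlinear differential equations}, Proc. Nat. Acad. Sci. USA 47 (1961), 1824--1831.
\bibitem{Pa} M. O. Paulsen, \emph{The shallow-water limit of linear water waves over a discontinuous bottom}, arXiv:2609.10170.
\bibitem{Po} T. de Poyferr\'e, \emph{A priori estimates for water waves with emerging bottom}, Arch. Ration. Mech. Anal. 232 (2019), 763--812.
\bibitem{SW} G. Schneider, C. E. Wayne, \emph{The long-wave limit for the water wave problem I. The case of zero surface tension}, Comm. Pure Appl. Math. 53 (2000), 1475--1535.
\bibitem{Sm} W. R. Smythe, \emph{Static and Dynamic Electricity}, McGraw-Hill, 1950.
\bibitem{TZ} B. Texier, K. Zumbrun, \emph{Nash--Moser iteration and singular perturbations}, Ann. Inst. H. Poincar\'e C 28 (2011), 499--527.
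\bibitem{Tuck} E. O. Tuck, \emph{Matching problems involving flow through small holes}, Adv. Appl. Mech. 15 (1975), 89--158.
\end{thebibliography}

\end{document}
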